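# Anderson localization for any number of interacting quasiperiodic particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Anderson and dynamical localization at large coupling for $N$ interacting particles on $\mathbb Z^\nu$ in a common analytic quasiperiodic potential, for all $N$ and $\nu$. For generic potentials, localization holds on the whole spectrum. Bourgain and Kachkovskiy proved Anderson localization for $N=2$, $\nu=1$. For two particles in a symmetric potential, we also shrink their excluded energy windows by a power of the coupling.

## 1. Introduction

On $\ell^2((\mathbb Z^\nu)^N)$ consider
$$
\mathbf H=\Delta+\lambda\sum_{i=1}^N v(\theta_i+n_i\cdot\omega)+U(n_1,\dots,n_N).\tag{1}
$$
Here $\Delta$ is the nearest-neighbour adjacency operator and $\omega\in[0,1]^\nu$. The function $v$ is real analytic on $\mathbb T=\mathbb R/\mathbb Z$, nonconstant, and has mean zero. All particles have the same frequency.

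### Previous results

Bourgain and Kachkovskiy [BK, Theorems 2.2 and 2.3] treat $N=2$, $\nu=1$, with $v$ of least period $1$. They assume that $U=O(\lambda)$ and that $U$ has polynomially many patterns on boxes. For large $\lambda$, each $\theta$, and $\omega$ outside a set of small measure, they prove Anderson localization in two cases.

* It holds on the whole spectrum if $v$ is *asymmetric*. This means that no translate of $v$ is odd and that $v(\cdot+\frac12)\ne-v$.
* If $v$ is symmetric and extends analytically to $|\operatorname{Im}z|\le20$, it holds at distance at least $\lambda e^{-(\log\lambda)^\mu}$ from the values of $U$. Here $\mu>0$, and their initial-scale estimate requires $\mu<1$.

To my knowledge, these are the best results for (1) with analytic $v$ and $N\ge2$.

The multidimensional theorems of Bourgain–Goldstein–Schlag [BGS], Bourgain [B] and Jitomirskaya–Liu–Shi [JLS] need independent frequencies in different lattice directions. It is noted in [JLS] that the proof there does not apply to interacting particles. The fixed-frequency theorem of Cao–Shi–Zhang [CSZ] concerns one particle. Localization for arbitrary $N$ is known for random potentials [AW, CS] and for special deterministic potentials with discontinuous sampling functions [Ch].

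### Results

Throughout, $|\cdot|$ is the maximum norm, $\|\cdot\|$ is the $\ell^2$ or operator norm, and $Q_L=[-L,L]^d\cap\mathbb Z^d$.

We say that $u:\mathbb Z^d\to\mathbb R$ has **pattern exponent** $\kappa$ if the following holds for each integer $L\ge2$. There is a set $\mathcal N_L$ of at most $L^\kappa$ translates of $u$ such that every translate of $u$ is uniformly within $e^{-L}$, on $Q_L$, of a member of $\mathcal N_L$.

This class contains the interactions of [BK], with $\kappa$ independent of their strength. It also contains all exponentially decaying pair interactions (Section 8).

We say that an operator $H$ is **localized on** $\mathcal E\subset\mathbb R$ if:

* its spectrum in $\mathcal E$ is pure point;
* the corresponding eigenfunctions satisfy $|\psi(n)|\le C_\psi\lambda^{-|n|/2}$;
* $\sup_t\big\||n|^p e^{-itH}1_{\mathcal E}(H)\phi\big\|<\infty$ for all $p>0$ and all finitely supported $\phi$.

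Call $v$ **$N$-nondegenerate** if $s\mapsto\sum_{i=1}^N v(\theta_i+s\xi_i)$ is nonconstant for all $\theta\in\mathbb T^N$ and $\xi\in\mathbb R^N\setminus\{0\}$. For $N=2$ this is exactly asymmetry [BK, Lemma 3.1].

A generic analytic $v$ is $N$-nondegenerate for all $N$. An explicit example is $\cos2\pi x+\eta/(2-\cos2\pi x)$ minus its mean, for any $\eta\ne0$. Both claims are proved in Section 8.

**Theorem 1.** Fix $N\ge2$, $\nu\ge1$, $v$ and $\kappa$. There are $c,\lambda_0>0$ with the following property. Let $\lambda\ge\lambda_0$, and let $U/\lambda$ have pattern exponent $\kappa$. Then there is a set $\Omega\subset[0,1]^\nu$ of measure at least $1-\lambda^{-c}$ such that the following hold for every $\theta\in\mathbb T^N$, almost every $\omega\in\Omega$, and all translates of $U$.

1. If $v$ is $N$-nondegenerate, then $\mathbf H$ is localized on $\mathbb R$.
2. If $N=2$, then for any $v$ the operator $\mathbf H$ is localized on $\{E:\operatorname{dist}(E,\operatorname{ran}U)\ge\lambda^{1-c}\}$.
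3. If $v=\cos2\pi x$, then $\mathbf H$ is localized on the set of energies at distance at least $\lambda^{1-c}$ from $\operatorname{ran}U+[-(N-2)\lambda,(N-2)\lambda]$.

The main novelty is that $N$ and $\nu$ are arbitrary. Even for $N=2$, $\nu=1$, the theorem improves both theorems of [BK]:

* the excluded windows gain a power of $\lambda$;
* the bound on $U$ and the condition on the analyticity strip are removed;
* interactions of infinite range, with infinitely many values, are allowed;
* localization is also dynamical.

Equal phases $\theta_1=\dots=\theta_N$ are permitted, so bosons and fermions are covered.

The theorem does not give complete localization for the pure cosine, and $\lambda_0$ depends on $N$. Unlike in [BK], the set $\Omega$ is not described by a Diophantine condition.

We deduce Theorem 1 from a more general statement. Let $M_1,\dots,M_b$ be integer $m\times d$ matrices with $\bigcap_j\ker M_j=\{0\}$. For $\omega\in\mathbb R^b$ put $n*\omega=\sum_j\omega_jM_jn$. For real-analytic $w:\mathbb T^m\to\mathbb R$ define
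$$
H_u(\omega,\theta)=\lambda^{-1}\Delta+w(\theta+n*\omega)+u(n)\quad\text{on }\ell^2(\mathbb Z^d).
$$
Let $\Xi$ be the set of $\xi\in\bigcup_jM_j\mathbb R^d$ with $|\xi|=1$. The set of **flat values** of $w$ is
$$
F=\{e\in\mathbb R:\ \text{there are }\theta\in\mathbb T^m,\ \xi\in\Xi\text{ with }w(\theta+s\xi)=e\text{ for all }s\in\mathbb R\}.
$$
Let $\mathcal H$ be the pointwise closure of the set of translates of $u$.

**Theorem 2.** There are $c,\lambda_0>0$, depending only on $w$, $(M_j)$ and $\kappa$, with the following property. Let $\lambda\ge\lambda_0$, and let $u$ have pattern exponent $\kappa$. Then there is $\Omega\subset[0,1]^b$ of measure at least $1-\lambda^{-c}$ such that, for every $\theta$ and almost every $\omega\in\Omega$, all the operators $H_{u'}(\omega,\theta)$ with $u'\in\mathcal H$ are localized on
$$
\mathcal E=\{E:\operatorname{dist}(E,F+\operatorname{ran}u)\ge\lambda^{-c}\}.
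$$
If $F=\emptyset$, then $\mathcal E=\mathbb R$.

### Method

We use Bourgain's scheme of resonance-free annuli [B] and the matrix Cartan argument of [BGS]. In [BK], the large deviation estimate is proved on all lines in the phase torus. We prove it on all *analytic curves* in frequency–phase–energy space that are close to such lines.

We then show that a semialgebraic set contains a holomorphic arc of controlled size through each of its points, except over a small set of frequencies. The shift by a distant lattice vector turns this arc into an almost straight curve, to which the large deviation estimate applies. Consequently each new distant resonance lowers the dimension of the resonant set.

This one lemma replaces both the planar lattice-point count and the Kakeya estimates of [BK]. The construction of the arcs follows the root-tracking idea of Zariski equisingularity (see [PP]). Compare also the complex cells of [BN].

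## 2. Tools

Constants $C$ depend only on the *data* $w,(M_j),\kappa$, and may change from line to line.

A semialgebraic set has **complexity** at most $B$, where $B\ge2$, if it is a Boolean combination of sign conditions on at most $B$ polynomials of degree at most $B$. The number of variables is always bounded in terms of the data. We use the following facts.

**(S1)** A set defined by a first-order formula involving at most $B$ polynomials of degree at most $B$ has complexity at most $B^C$ [BPR, Chapter 14]. This covers projections, closures and neighbourhoods.

**(S2)** If $Y\neq\emptyset$ is semialgebraic, then $\dim(\overline Y\setminus Y)<\dim Y$. Projections do not increase dimension, and projections with finite fibres preserve it [BCR].

**(S3)** If $Z\subset[-2,2]^b$ has complexity at most $B$ and $0<r\le1$, then
$$\operatorname{mes}(Z+[-r,r]^b)\le\operatorname{mes}Z+B^Cr.$$
To see this, thicken $Z$ in one coordinate at a time and use Fubini. By (S1), every line meets each intermediate set in at most $B^C$ intervals.

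**(S4)** For $T\ge2$, some real polynomial of degree at most $T^C$ approximates $w$ within $e^{-T}$ on $[-T,T]^m$. To obtain it, truncate the Fourier series at order $CT$, and then truncate the Taylor series of each term at order $CT^2$.

**Cartan's estimate** [L, §11.3]. Let $s_1\in\mathbb R$. Suppose that $\varphi$ is holomorphic with $|\varphi|\le1$ on $|s-s_1|\le6r$, and that $|\varphi(s_1)|\ge e^{-T_0}$ with $T_0\ge1$. Then
$$
\operatorname{mes}\{s\in[s_1-r,s_1+r]:|\varphi(s)|<e^{-T}\}\le Cre^{-T/(CT_0)}.\tag{2}
$$

**Lemma 3.** There is an integer $q\ge1$ such that, for all $\theta$, all $\xi\in\Xi$ and all $e\in\mathbb R$,
$$
\max_{0\le j\le q}\Big|\partial_s^j\big(w(\theta+s\xi)-e\big)\big|_{s=0}\Big|\ge C^{-1}\min\{1,\operatorname{dist}(e,F)\}^C.
$$

*Proof.* We may assume $|e|\le\sup|w|+1$, and treat each subspace $M_i\mathbb R^d$ separately. Then $(\theta,\xi,e)$ ranges over a compact subset $\mathcal K$ of $\mathbb T^m\times M_i\mathbb R^d\times\mathbb R$.

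Denote the $j$-th derivative by $c_j(\theta,\xi,e)$. All the $c_j$ extend holomorphically to one complex neighbourhood of $\mathcal K$. Increasing chains of coherent ideal sheaves are locally stationary [GR]. Hence there is $q$ such that, near $\mathcal K$, the vanishing of $c_0,\dots,c_q$ implies the vanishing of all $c_j$. At such a real point, $e\in F$.

Now apply the Łojasiewicz inequality [BM] to $\sum_{j\le q}c_j^2$ on $\mathcal K$. The distance from $(\theta,\xi,e)$ to its zero set is at least $\operatorname{dist}(e,F)$. ∎

## 3. Holomorphic arcs in semialgebraic sets

Call a holomorphic function $f$ on a disc **$B$-algebraic** if $P(t,f(t))\equiv0$ for some nonzero polynomial $P$ of degree at most $B$. We need two elementary facts.

**(A1)** Let $g_1,\dots,g_l$ be $B$-algebraic, with $l$ bounded. Let $P(t,y_1,\dots,y_l,x)$ have degree at most $B$, and let its leading coefficient in $x$ be a nonzero polynomial in $t$ alone. Then any holomorphic solution $f$ of $P(t,g(t),f(t))=0$ is $B^C$-algebraic. In particular, linear combinations of the $g_i$ are $B^C$-algebraic.

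Indeed, eliminate the $y_i$ one at a time by taking resultants with the equations of the $g_i$. By the product formula for the resultant, the leading coefficient in $x$ remains a nonzero polynomial in $t$.

**(A2)** If $f$ is $B$-algebraic and has no zeros in $|t|<r$, then
$$|f(t)-f(0)|\le\tfrac15|f(0)|\quad\text{for }|t|<r/(CB).$$

Indeed, a nonconstant $f$ takes each value at most $B$ times. The image of $\log f$ therefore contains no disc of radius greater than $\pi B$. Bloch's theorem gives $|f'/f|\le CB/r$ on $|t|\le r/2$, and the claim follows by integration.

Let $\mathbf e_1,\dots,\mathbf e_b$ be the standard basis of $\mathbb R^b$.

**Lemma 4.** Let $Y\subset[-2,2]^b\times[-2,2]^l$ have complexity at most $B$, where $l\le m+1$. There is a nonzero real polynomial $\Phi_Y(\omega)$ of degree at most $B^C$ with the following property.

Suppose that $(\omega,y)\in Y$, that $1\le j\le b$, and that $\Phi_Y(\omega+t\mathbf e_j)\ne0$ for all complex $|t|<r$. Then there is a holomorphic map $g$ on $|t|<rB^{-C}$ such that
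$$
g(0)=y,\qquad|g(t)-y|\le1,\qquad(\omega+t\mathbf e_j,g(t))\in Y\ \text{ for real }t.
$$

*Proof.* We first prove the following claim by induction on $l$.

*Claim.* Let $\mathcal Q$ be a family of at most $B$ real polynomials in $(\omega,y)$ of degree at most $B$. There is a nonzero real polynomial $\Phi(\omega)$ of degree at most $B^C$ with the following property. Whenever $(\omega,y)$ is real and $\Phi(\omega+t\mathbf e_j)\ne0$ for $|t|<r$, there is a holomorphic map $g$ on $|t|<rB^{-C}$ such that:

* $g(0)=y$, and $g$ is real for real $t$;
* the coordinates of $g$ are $B^C$-algebraic;
* along $(\omega+t\mathbf e_j,g(t))$, each member of $\mathcal Q$ vanishes identically or nowhere.

Discard the zero members of $\mathcal Q$, and let $P$ be the product of the others. If $P$ does not depend on $y$, take $\Phi=P$ and $g$ constant. This covers $l=0$.

Otherwise, make a real linear change of the variables $y$ so that the leading coefficient of $P$ in $y_l$ is a nonzero polynomial $\alpha(\omega)$. By (A1), this change is harmless. Apply the induction hypothesis to the principal subresultant coefficients of $P$ and $\partial P/\partial y_l$ with respect to $y_l$. This gives a polynomial $\Phi'$. Put $\Phi=\alpha\Phi'$.

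Given $(\omega,y)$, $j$ and $r$ as in the claim, the induction hypothesis supplies $g_1,\dots,g_{l-1}$. On their disc, consider the polynomial
$$
x\mapsto P(\omega+t\mathbf e_j,g_1(t),\dots,g_{l-1}(t),x).
$$
Its degree is independent of $t$. So is its number of distinct roots, since that number is determined by which principal subresultant coefficients vanish [BPR, Chapter 4].

Its distinct roots are therefore holomorphic functions $f_1,f_2,\dots$ with pairwise disjoint graphs. They are $B^C$-algebraic by (A1). The leading coefficient in $y_l$ of any member of $\mathcal Q$ divides $\alpha$. By continuity of roots, the zero set of that member over the disc is a union of some of these graphs.

By (A2), after shrinking the disc by a factor $B^{-C}$, every difference $f_i-f_{i'}$ changes by at most one fifth of its modulus at $t=0$.

Number the roots so that $f_1(0)$ is nearest to $y_l$. The function $f^*(t)=\overline{f_1(\bar t)}$ is also one of the roots, and $|f^*(0)-y_l|=|f_1(0)-y_l|$. Define
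$$
g_l(t)=y_l+\tfrac12\big(f_1(t)-f_1(0)\big)+\tfrac12\big(f^*(t)-f^*(0)\big).
$$
This function is real for real $t$ and is $B^C$-algebraic.

If $y_l=f_1(0)$, then $g_l=f_1=f^*$. Otherwise, for each $i$, the function $g_l-f_i$ differs from its value at $0$ by at most
$$
\tfrac1{10}\big(|f_1(0)-f_i(0)|+|f^*(0)-f_i(0)|\big)\le\tfrac25|y_l-f_i(0)|,
$$
so it never vanishes. Thus the graph of $g_l$ either is one of the root graphs or avoids them all. This proves the claim.

Apply the claim to the polynomials defining $Y$, together with $y_1-3,\dots,y_l-3$. All their signs are constant for real $t$, so the real arc stays in $Y$. The functions $g_i-3$ have no zeros, and $|g_i(0)-3|\le5$. One more application of (A2) gives $|g(t)-y|\le1$ on a disc smaller by a factor $B^{-C}$. ∎

## 4. The inductive statement

### Scales

Put $J=b+m+2$ and $\beta=2d+8$. We choose an integer $a$ sufficiently large in terms of the data. We then take $\lambda$ sufficiently large in terms of the data and $a$. **The constants $C,K,K_1$ below do not depend on $a$ or $\lambda$.**

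For an integer $\ell$ specified next, set $\delta_{-1}=1$ and, for $k\ge0$,
$$
L_k=\ell^{a^k},\qquad p_k=\frac{\delta_{k-1}}{L_{k+J+2}},\qquad
\delta_k=\begin{cases}p_k^{2q},&k\le J,\\ e^{-\sqrt{L_k}},&k>J.\end{cases}
$$
Then $\delta_J=\ell^{-\sigma}$, with $\sigma$ independent of $\ell$. Set
$$
\ell=\lfloor\lambda^{1/(2\sigma+2)}\rfloor,\qquad\gamma=\tfrac12\log\lambda,\qquad\gamma_0=\gamma+2,\qquad\gamma_{k+1}=\gamma_k-3L_k^{-1/2}.
$$
For large $\lambda$, any fixed power of $L_{k+J+2}$ is much smaller than $e^{\sqrt{L_k}}$, uniformly in $k$. The sequences $p_k$ and $\delta_k$ decrease, and
$$
e^{-\sqrt{L_k}}\le\delta_k\le p_k,\qquad\gamma+1\le\gamma_k\le\ell^{1/8},\qquad2d\lambda^{-1}e^{\gamma_0}\le\delta_J,\tag{3}
$$
$$
p_i\le\delta_{i-1}L_k^{-a}\le L_k^{-a}\qquad\text{whenever }k\le i+J+1.\tag{4}
$$

Choose $c>0$ so small that the lower bound in Lemma 3 is at least $3/\ell$ whenever $\operatorname{dist}(e,F)\ge\lambda^{-c}$. We also require $\lambda^{-c}\ge\ell^{-1/2}$.

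Every $u'\in\mathcal H$ is within $e^{-L}$ on $Q_L$ of a member of $\mathcal N_L$. Taking $L=2$, we see that a fixed family of at most $C$ unit intervals covers the spectra of all the $H_{u'}(\omega,\theta)$.

It therefore suffices to treat one unit interval while removing frequencies of measure at most $2/\ell$. After subtracting a constant from $u$, we may take this interval to be $[0,1]$. Put $\mathcal E_*=\mathcal E\cap[0,1]$.

### Good sites

Write $z=(\omega,\theta,E)$ and $T_nz=(\omega,\theta+n*\omega,E)$. A **box** is a product of nonempty finite intervals of integers. Let $A_\Lambda(z)$ be the restriction of $H_{u'}(\omega,\theta)-E$ to $\Lambda$. We suppress $u'\in\mathcal H$ from this notation.

For a finite matrix indexed by lattice sites, put
$$
\|G\|_k^2=\sum_{x,y}|G(x,y)|^2e^{2\gamma_k|x-y|}.
$$
For real $z$ define
$$
\rho_k(z)=\inf\big\{\|A_\Lambda(z)^{-1}\|_k^{-1}:\ u'\in\mathcal H,\ \Lambda\subset Q_{L_k}\text{ a box}\big\}.
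$$
A singular matrix contributes the value $0$.

Suppose that the matrix with entries $|(A-A')(x,y)|e^{\gamma_k|x-y|}$ has operator norm at most $\eta$. The resolvent identity gives $\|A^{-1}-A'^{-1}\|_k\le\eta\|A^{-1}\|_k\|A'^{-1}\|_k$. Hence
$$
\big|\|A^{-1}\|_k^{-1}-\|A'^{-1}\|_k^{-1}\big|\le\eta.\tag{5}
$$
This extends to singular matrices by continuity. In particular:

* replacing $\mathcal H$ by $\mathcal N_{L_k}$ changes $\rho_k$ by at most $e^{-L_k}\le\delta_k/2$;
* $\rho_k(T_nz)$ is $1$-Lipschitz in $E$ and $C(|n|+L_k)$-Lipschitz in $z$.

A site $n$ is **$i$-good for $z$** if $\rho_i(T_nz)>\delta_i$. Otherwise it is **$i$-bad**. Since $\mathcal H$ is translation invariant, for an $i$-good site $n$ we have $\|A_\Lambda(z)^{-1}\|_i\le\delta_i^{-1}$ for all $u'$ and all boxes $\Lambda\subset n+Q_{L_i}$.

Let $W$ be a box or $\mathbb Z^d$, let $f$ be a function on $W$, and let $n\in W$ be $i$-good. Apply Poisson's formula in $\Lambda=W\cap(n+Q_{L_i})$. By (3), with $\gamma_i'=\gamma_i-2L_i^{-1/2}$,
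$$
|f(n)|\le\delta_i^{-1}\|A_Wf\|_{\ell^2(\Lambda)}+e^{-\gamma_i'(L_i+1)}\max_{n'\in W,\ |n'-n|\le L_i+1}|f(n')|.\tag{6}
$$

Suppose now that all sites of $W$ within distance $r$ of $n$ are $i$-good, and that $A_Wf=0$ within distance $r+L_i$ of $n$. Iterating (6) a total of $\lfloor r/(L_i+1)\rfloor+1$ times gives
$$
|f(n)|\le e^{-\gamma_i'r}\max_{n'\in W,\ |n'-n|\le r+L_i+1}|f(n')|.\tag{7}
$$

**Lemma 5.** Let $0\le k-J-1\le i<k$. Suppose that a box $W\subset Q_{L_k}$ contains at most $D$ sites that are $i$-bad for $z$. Then $A_W(z)$ has at most $D$ eigenvalues, counted with multiplicity, of modulus at most $\delta_iL_k^{-d}$.

*Proof.* Otherwise the corresponding spectral subspace contains a unit vector $f$ that vanishes at all bad sites. At every good site, (6) gives $|f(n)|\le L_k^{-d}+e^{-L_i}\le2L_k^{-d}$. Hence $\|f\|^2\le4(3L_k)^dL_k^{-2d}<1$, a contradiction. ∎

### Admissible curves

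Fix $h\in(0,\frac12]$ such that $w$ is holomorphic and bounded on $|\operatorname{Im}\theta|\le4h$. A curve $z(s)$ is **$k$-admissible** if it is holomorphic on $|s|<2h$, is real for real $s$, and satisfies
$$
|z(s)-z(0)-(0,s\xi,0)|\le L_k^{-3}\qquad(|s|<2h)
$$
for some $\xi\in\Xi$. If $z(s)$ is $k$-admissible and $|n|\le L_k$, then $T_nz(s)$ is $(k-1)$-admissible.

Given $\Omega_k\subset[0,1]^b$, put
$$
\mathcal P_k=\{(\omega,\theta,E)\in\Omega_k\times\mathbb R^m\times\mathbb R:\ \operatorname{dist}(E,\mathcal E_*)\le1/L_k\}.
$$
This set is invariant under every $T_n$.

**Proposition 6.** There are semialgebraic sets
$$[0,1]^b=\Omega_0=\dots=\Omega_J\supset\Omega_{J+1}\supset\cdots,$$
with $\Omega_k$ of complexity at most $L_k$, such that the following hold.

**(LD$_k$)** For $k\ge0$ and every $k$-admissible curve,
$$
\operatorname{mes}\{s\in[-h,h]:\ z(s)\in\mathcal P_k,\ \rho_k(z(s))\le4\delta_k\}\le p_k.
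$$

**(Fr$_k$)** For $k>J$, we have $\operatorname{mes}(\Omega_{k-1}\setminus\Omega_k)\le1/L_{k-1}$. Every real point within $1/L_k$ of a point of $\mathcal P_k$ lies in $\mathcal P_{k-1}$.

**(An$_k$)** For $k>J$ and every $z\in\mathcal P_k$, there are integers $i,R$ with
$$
k-J-1\le i\le k-2,\qquad L_{k-1}\le R,\qquad R^\beta\le L_k^{1/4},\tag{8}
$$
such that every site $n$ with $R\le|n|\le R^\beta$ is $i$-good for $z$.

## 5. A distant resonance lowers the dimension

Let $X=[-2,2]^{b+m+1}$.

**Lemma 7.** There is $K$, depending only on the data, with the following property. Assume (LD$_i$). Let $Y\subset X$ have complexity at most $B$, where $B\ge L_i$, and let $R\ge B^K$. Then there exist:

* a set $\Sigma(Y,R)\subset[-2,2]^b$ of complexity at most $R$ and measure at most $R^{-1/3}$;
* for each $n\in\mathbb Z^d$ with $|n|\ge R$, a set $Y_n\subset Y$ of complexity at most $|n|^K$, which is empty or has dimension less than $\dim Y$.

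These sets satisfy the following. Suppose that $z=(\omega,\theta,E)\in Y$ and that

1. $\omega\notin\Sigma(Y,R)$;
2. the closed real ball of radius $p_i$ about $z$ lies in $\mathcal P_i$;
3. $\rho_i(T_nz)\le2\delta_i$.

Then some $z'\in Y_n$ satisfies $|z'-z|\le p_i$.

*Proof.* **The set $\Sigma$.** Take $\Phi_Y$ from Lemma 4, with $y=(\theta,E)$. Let $\Sigma(Y,R)$ be the set of $\omega\in[-2,2]^b$ such that $\Phi_Y(\omega+t\mathbf e_j)=0$ for some $j$ and some complex $|t|<R^{-1/2}$.

On almost every line parallel to $\mathbf e_j$, the polynomial $\Phi_Y$ has at most $B^C$ complex zeros. By Fubini, $\operatorname{mes}\Sigma(Y,R)\le B^CR^{-1/2}$. By (S1), its complexity is at most $B^C$. Both stated bounds follow when $K$ is large.

**The set $Y_n$.** In the definition of $\rho_i$, replace $\mathcal H$ by $\mathcal N_{L_i}$, and replace $w$ by the polynomial from (S4) with $T=C|n|$. Call the result $\tilde\rho$. By (5),
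$$|\tilde\rho(T_nz)-\rho_i(T_nz)|\le\delta_i\qquad(z\in X).$$
Put $S=\{z\in X:\tilde\rho(T_nz)\le3\delta_i\}$.

By Cramer's rule, the condition $\|A^{-1}\|_i^{-1}\le3\delta_i$ is the polynomial inequality $(\det A)^2\le9\delta_i^2\|\operatorname{adj}A\|_i^2$. There are at most $L_i^C$ choices of $(u',\Lambda)$. So $S$ is closed and has complexity at most $|n|^C$. Define
$$
Y_n=Y\cap S\cap\overline{Y\setminus S}.
$$
Its complexity is at most $|n|^C$ by (S1). It is contained in $\overline{Y\setminus S}\setminus(Y\setminus S)$, so (S2) gives the dimension bound.

**Finding $z'$.** Since the $M_j$ have no common kernel, we can choose $j$ with $|M_jn|\ge|n|/C$. Let $g$ be the arc through $z$ given by Lemma 4 with $r=R^{-1/2}$. Put
$$
\zeta(s)=(\omega+t\mathbf e_j,\,g(t)),\qquad t=s/|M_jn|.
$$
For large $K$, this is defined on $|s|<1$. The Schwarz lemma gives
$$
|\zeta(s)-z|\le B^CR^{-1/2}|s|\le L_i^{-3}|s|.\tag{9}
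$$
With $\xi=M_jn/|M_jn|\in\Xi$, we have
$$
T_n\zeta(s)=T_nz+(0,s\xi,0)+(\zeta(s)-z).
$$
Hence $T_n\zeta$ is $i$-admissible.

For $0\le s\le2p_i$, the point $\zeta(s)$ lies in $Y$. By (9) it is within $p_i$ of $z$, so $T_n\zeta(s)\in\mathcal P_i$. By (LD$_i$), some $s_1\in[0,2p_i]$ satisfies $\rho_i(T_n\zeta(s_1))>4\delta_i$. Thus $\zeta(s_1)\notin S$, whereas $\zeta(0)\in S$.

Let $s_*$ be the last point of $[0,s_1]$ with $\zeta(s_*)\in S$. Then $z'=\zeta(s_*)$ belongs to $Y_n$ and is within $p_i$ of $z$. ∎

## 6. Proof of Proposition 6

### Step 0. The initial scales

Let $k\le J$ and let $z(s)$ be $k$-admissible. We may assume that $z(s)\in\mathcal P_k$ for some $s\in[-h,h]$. Then $E(0)$ is within $\ell^{-1}+\ell^{-3}$ of $\mathcal E_*$.

For $n\in Q_{L_k}$ and $u'\in\mathcal N_{L_k}$, consider the diagonal entry
$$
f(s)=w(\theta(s)+n*\omega(s))+u'(n)-E(s).
$$
On $|s|<2h$, it differs by at most $C\ell^{-2}$ from
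$$w(\theta(0)+n*\omega(0)+s\xi)+u'(n)-E(0).$$
Lemma 3, the choice of $c$ and Cauchy's estimates give
$$
\max_{0\le j\le q}|f^{(j)}(s)|\ge1/\ell,\qquad\max_{1\le j\le q+1}|f^{(j)}(s)|\le C\qquad(s\in[-h,h]).
$$

Divide $[-h,h]$ into at most $C\ell$ intervals, on each of which a single derivative of order $j\le q$ has modulus at least $1/(2\ell)$. Let $\tau<1/(2\ell)$. On such an interval, the set $\{|f|\le\tau\}$ is empty if $j=0$. Otherwise it has measure at most $C(2\ell\tau)^{1/j}$, by the standard sublevel estimate. Hence
$$
\operatorname{mes}\{s\in[-h,h]:|f(s)|\le\tau\}\le C\ell^2\tau^{1/q}.
$$

Take $\tau=7(3L_k)^d\delta_k$ and sum over $n$ and $u'$. By (4), the exceptional set has measure at most $L_k^Cp_k^2\le p_k$.

Outside this set, the diagonal part $A^0$ of each $A_\Lambda$ satisfies $\|(A^0)^{-1}\|_k^{-1}\ge7\delta_k$. By (3) and (5), restoring the hopping costs at most $\delta_k$. Passing from $\mathcal N_{L_k}$ to $\mathcal H$ costs at most another $\delta_k$. So $\rho_k>4\delta_k$, which proves (LD$_k$).

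For the rest of this section, let $k>J$ and assume the proposition for all smaller indices.

### Step 1. Construction of $\Omega_k$

For a large integer $K_1$, put
$$R_0=L_{k-1},\qquad R_t=R_{t-1}^{K_1},\qquad i_t=k-1-t\qquad(1\le t\le J).$$
Consider sequences of sites with $R_t\le|n_t|\le R_t^\beta$.

Starting from $Y(\emptyset)=X$, define
$$
Y(n_1,\dots,n_t)=Y(n_1,\dots,n_{t-1})_{n_t}
$$
by Lemma 7, applied with $i=i_t$, $B=R_{t-1}^{\beta K}$ and $R=R_t$. This is permitted if $K_1\ge\beta K^2$. Since $\dim X=J-1$, every set $Y(n_1,\dots,n_J)$ is empty.

Let $\Sigma$ be the union of all the sets $\Sigma(Y(n_1,\dots,n_{t-1}),R_t)$. Fix $K_1$, depending only on the data, so large that
$$
\operatorname{mes}\Sigma\le\sum_{t=1}^J(3R_{t-1}^\beta)^{dJ}R_t^{-1/3}\le L_{k-1}^{-2}.
$$
Define
$$
Z=\Sigma\cup\big([-2,2]^b\setminus\Omega_{k-1}\big),\qquad
\Omega_k=\Omega_{k-1}\setminus\big(Z+[-L_k^{-1},L_k^{-1}]^b\big).
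$$
The number $R_J^\beta$ and the complexities of $Z$ and $\Omega_k$ are all at most $L_{k-1}^C$. For large $a$, this is at most $L_k^{1/4}$. By (S3),
$$
\operatorname{mes}(\Omega_{k-1}\setminus\Omega_k)\le L_{k-1}^{-2}+L_{k-1}^C/L_k\le1/L_{k-1}.
$$
Every frequency within $1/L_k$ of a point of $\Omega_k$ lies in $\Omega_{k-1}\setminus\Sigma$. Since $2/L_k\le 1/L_{k-1}$, this proves (Fr$_k$).

### Step 2. A good annulus

Let $z\in\mathcal P_k$. By periodicity in $\theta$, we may assume $z\in X$. Each pair $(i_t,R_t)$ satisfies (8). If (An$_k$) fails at $z$, then for each $t$ there is an $i_t$-bad site $n_t$ with $R_t\le|n_t|\le R_t^\beta$.

Starting from $z_0=z$, we construct points
$$
z_t\in Y(n_1,\dots,n_t)\quad\text{with}\quad|z_t-z|\le2p_{i_t}.
$$
Suppose that $z_{t-1}$ has been constructed, and write $i=i_t$. By (4),
$$|z_{t-1}-z|\le2p_{i+1}\le2\delta_iL_k^{-a}\le p_i.$$
The Lipschitz bound then gives
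$$
\rho_i(T_{n_t}z_{t-1})\le\delta_i+CL_k^{1-a}\delta_i\le2\delta_i.
$$
The ball of radius $p_i$ about $z_{t-1}$ lies within $2p_i\le1/L_k$ of $z$. It is therefore contained in $\mathcal P_{k-1}\subset\mathcal P_i$, and the frequency of $z_{t-1}$ is not in $\Sigma$. Lemma 7 supplies $z_t$.

The existence of $z_J$ contradicts $Y(n_1,\dots,n_J)=\emptyset$. This proves (An$_k$).

### Step 3. Boxes with few bad sites

Fix a $k$-admissible curve $z(s)$, a potential $u'\in\mathcal H$, a box $W\subset Q_{L_k}$, and integers $i,R$ satisfying (8). Put $D=(2R)^d$ and $A(s)=A_W(z(s))$.

Let $I$ be the set of $s\in[-h,h]$ such that $z(s)\in\mathcal P_k$ and at most $D$ sites of $W$ are $i$-bad for $z(s)$. We claim that
$$
\operatorname{mes}\{s\in I:\|A(s)^{-1}\|>\exp(R^{\beta/2})\}\le e^{-R}.\tag{10}
$$

Put $\eta=\delta_iL_k^{-d}$ and $r=\eta/L_k$, and fix $s_0\in I$. By Cauchy's estimates, $\|A'(s)\|$ and $|z'(s)|$ are at most $C$ on $|s|\le3h/2$.

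*A nearby point with a moderate inverse.* The interval $[s_0-r,s_0+r]\cap[-h,h]$ has length at least $r$. By (Fr$_k$), we have $z(s)\in\mathcal P_{k-1}$ on this interval.

Apply (LD$_{k-1}$) to the curves $T_nz(s)$ for $n\in W$. By (4),
$$
|W|\,p_{k-1}\le(3L_k)^d\delta_{k-2}L_k^{-a}<r.
$$
So the interval contains a point $s_1$ at which every site of $W$ is $(k-1)$-good. Lemma 5, with no bad sites, gives
$$\|A(s_1)^{-1}\|\le L_k^d/\delta_{k-1}\le e^R.$$

*A determinant of low rank.* Let $\Pi$ be the spectral projection of $A(s_0)$ for $[-\eta,\eta]$. By Lemma 5, $\operatorname{rank}\Pi\le D$.

Put $\tilde A(s)=A(s)+3\eta\Pi$. Then $\|\tilde A(s_0)^{-1}\|\le1/\eta$, and hence $\|\tilde A(s)^{-1}\|\le2/\eta$ on the complex disc $|s-s_0|\le20r$. On this disc define
$$
V(s)=A(s)\tilde A(s)^{-1}=1-3\eta\Pi\tilde A(s)^{-1},\qquad\varphi(s)=7^{-2D}\det V(s).
$$

All singular values of $V$ are at most $7$. At most $2D$ of them differ from $1$, because $V^*V-1$ has rank at most $2D$. Therefore
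$$
|\varphi|\le1,\qquad\|A^{-1}\|\le\frac2\eta\|V^{-1}\|\le\frac2{\eta|\varphi|}.
$$
At $s_1$, the matrix $V^{-1}=1+3\eta\Pi A^{-1}$ has norm at most $e^R$. Hence
$$
|\varphi(s_1)|\ge(7e^R)^{-2D}\ge\exp(-CR^{d+1}).
$$

Recall that $\beta/2=d+4$. If $\|A(s)^{-1}\|>\exp(R^{\beta/2})$, then $|\varphi(s)|<\exp(-R^{d+3})$. Apply (2) with centre $s_1$ and radius $2r$. Such points $s$ occupy measure at most $Cre^{-R^2/C}$ in $[s_0-r,s_0+r]$. At most $C/r$ of these intervals cover $I$, and (10) follows.

### Step 4. Proof of (LD$_k$)

Remove the sets in (10) for all $u'\in\mathcal N_{L_k}$ and all $W,i,R$. Their total measure is at most $L_k^Ce^{-L_{k-1}}\le p_k$.

Take a remaining $s$ with $z=z(s)\in\mathcal P_k$. Fix $u'\in\mathcal N_{L_k}$ and a box $\Lambda\subset Q_{L_k}$.

For $x\in\Lambda$, apply (An$_k$) to $T_xz$ to obtain $i$ and $R$. Put $r_x=R^\beta$ and $W=\Lambda\cap(x+Q_{r_x})$. All $i$-bad sites of $W$ are at distance less than $R$ from $x$. By the choice of $s$,
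$$\|A_W^{-1}\|\le e^{\sqrt{r_x}}.$$

Apply (7) to the column $A_W^{-1}(\cdot,x)$, with $r=r_x-R$. This is allowed because $R>L_i$. By symmetry of $A_W$,
$$
|A_W^{-1}(x,y)|\le\exp\big(\sqrt{r_x}-\gamma_i'(r_x-R)\big)\qquad(y\in W,\ |y-x|=r_x).
$$
We have $\gamma_k\le\gamma_i'-L_i^{-1/2}$, and $L_i,\gamma_0\le R\le r_x^{1/10}$. The sum of these bounds over all edges from $W$ to $\Lambda\setminus W$ is therefore at most $\frac12e^{-\gamma_k(r_x+1)}$.

Poisson's formula now gives, for every function $f$ on $\Lambda$ and every $x\in\Lambda$,
$$
|f(x)|\le e^{\sqrt{r_x}}\|A_\Lambda f\|_{\ell^2(W)}+\tfrac12e^{-\gamma_k(r_x+1)}\max_{x'\in\Lambda,\ |x'-x|\le r_x+1}|f(x')|.
$$
In particular, $A_\Lambda$ is injective. Take $f=A_\Lambda^{-1}(\cdot,y)$, multiply by $e^{\gamma_k|x-y|}$, and maximize over $x$. The first term is present only when $|x-y|\le r_x\le L_k^{1/4}$. We obtain
$$
\max_{x,y}|A_\Lambda^{-1}(x,y)|e^{\gamma_k|x-y|}\le2\exp\big((\gamma_0+1)L_k^{1/4}\big).
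$$
By (3), this implies $\|A_\Lambda^{-1}\|_k<\frac15e^{\sqrt{L_k}}=1/(5\delta_k)$. Passing from $\mathcal N_{L_k}$ to $\mathcal H$ gives $\rho_k(z)>4\delta_k$.

This proves (LD$_k$) and completes the proof of Proposition 6. ∎

## 7. Proof of Theorem 2

Put $\Omega=\bigcap_k\Omega_k$. By (Fr$_k$), $\operatorname{mes}\Omega\ge1-2/\ell$. Fix $\theta\in[0,1]^m$.

### Elimination of double resonances

Let $k>J$. Replace $w$ by the polynomial from (S4) with $T=CL_k$. Let $Y^k$ be the set of $(\omega,\theta,E)\in X$, with our fixed $\theta$, such that the modified matrix $A_{Q_L}$ is singular for some $L\le L_k$ and some $u'\in\mathcal N_{L_k}$.

The set $Y^k$ has complexity at most $L_k^C\le L_{k+1}$. Its fibres over $\omega$ are finite, so $\dim Y^k\le b$.

Apply Lemma 7 to $Y^k$ with $i=k-1$, $B=L_{k+1}$ and $R=L_{k+2}$. Let $Z_k$ be the projection to $\mathbb R^b$ of
$$\bigcup_{L_{k+2}\le|n|\le L_{k+4}}Y^k_n.$$
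The set $Z_k$ has dimension less than $b$, hence measure zero. Its complexity is at most $L_{k+4}^C$. Put
$$
\Gamma_k=\Sigma(Y^k,L_{k+2})\cup\big(Z_k+[-p_{k-1},p_{k-1}]^b\big).
$$
Since $J\ge4$, (4) and (S3) give
$$\operatorname{mes}\Gamma_k\le L_{k+2}^{-1/3}+L_{k+4}^{C-a}.$$
These bounds are summable. By Borel–Cantelli, for almost every $\omega\in\Omega$ there is $k_0>J$ such that $\omega\notin\Gamma_k$ for all $k\ge k_0$.

Fix such an $\omega$, take any $u'\in\mathcal H$, and write $H=H_{u'}(\omega,\theta)$. For $E\in\mathcal E_*$, the point $z=(\omega,\theta,E)$ lies in every $\mathcal P_k$. We have the following for $k\ge k_0$.

**(DR)** If $\operatorname{dist}(E,\operatorname{spec}H|_{Q_L})\le\delta_{k-1}/2$ for some $L\le L_k$, then every site $n$ with $L_{k+2}\le|n|\le L_{k+4}$ is $(k-1)$-good for $z$.

Indeed, the two approximations defining $Y^k$ move eigenvalues by at most $2\delta_k$. So there is $\hat z=(\omega,\theta,\hat E)\in Y^k$ with $|\hat E-E|\le\delta_{k-1}$. By (Fr$_k$) and (4), the ball of radius $p_{k-1}$ about $\hat z$ lies in $\mathcal P_{k-1}$. If $n$ were bad, then $\rho_{k-1}(T_n\hat z)\le2\delta_{k-1}$. Lemma 7 would then give $\omega\in\Gamma_k$, a contradiction.

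### Decay of solutions

**Lemma 8.** Let $k\ge k_0$ and $E\in\mathcal E_*$. Suppose that $H\psi=E\psi$, that $|\psi(n)|\le(1+|n|)^d$ for all $n$, and that
$$
\max_{Q_{L_{k-1}}}|\psi|\ge e^{-L_{k-1}}.\tag{11}
$$
Then $|\psi(n)|\le e^{-\gamma|n|}$ for all $|n|\ge L_{k+2}^2$.

*Proof.* Take $i,R$ from (An$_k$), and put $L=R^2\le L_k$. For $|n|=L+1$, apply (7) with $r=L-R$. This gives $|\psi(n)|\le(3L)^de^{-(L-R)}$. Hence
$$\|A_{Q_L}(z)(\psi|_{Q_L})\|\le e^{-L/2}.$$
By (11),
$$\operatorname{dist}(E,\operatorname{spec}H|_{Q_L})\le e^{L_{k-1}-L/2}\le\delta_{k-1}/2,$$
so (DR) applies.

For $L_{k+2}^2\le|n|\le L_{k+3}^2$, use (7) with $i=k-1$ and $r=|n|-L_{k+2}$. Since $\gamma_{k-1}'\ge\gamma+1$,
$$
|\psi(n)|\le(3|n|)^de^{-(\gamma+1)(|n|-\sqrt{|n|})}\le e^{-\gamma|n|}.
$$
Condition (11) persists when $k$ increases. The corresponding ranges of $n$ cover all $|n|\ge L_{k+2}^2$. ∎

By the generalized eigenfunction theorem (see [Ki, §7]), spectrally almost every $E$ admits a nonzero solution with $|\psi(n)|\le(1+|n|)^d$. Every nonzero solution satisfies (11) for large $k$.

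Thus spectrally almost every $E\in\mathcal E_*$ is an eigenvalue, so the spectrum in $\mathcal E_*$ is pure point. Lemma 8 also gives $|\psi(n)|\le C_\psi\lambda^{-|n|/2}$ for every eigenfunction with energy in $\mathcal E_*$.

### Dynamical localization

We use the standard summation over eigenfunctions. Let $(\psi_\alpha)$ be an orthonormal eigenbasis of $\operatorname{ran}1_{\mathcal E_*}(H)$. Let $k(\alpha)$ be the least $k\ge k_0$ for which $\psi_\alpha$ satisfies (11).

If $k(\alpha)=k$, Lemma 8 shows that $\psi_\alpha$ has at least half of its mass in $Q_{L_{k+2}^2}$, and that
$$\big\||n|^p\psi_\alpha\big\|\le C_pL_{k+2}^{2p}.$$
By Bessel's inequality, at most $2|Q_{L_{k+2}^2}|$ indices satisfy $k(\alpha)=k$.

Fix a site $x$. If $k(\alpha)=k>k_0$ and $L_{k-2}\ge|x|$, then minimality of $k$ gives $|\psi_\alpha(x)|<e^{-L_{k-2}}$. Since $\sum_kL_{k+2}^{2d+2p}e^{-L_{k-2}}<\infty$, we conclude that
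$$
\sum_\alpha|\psi_\alpha(x)|\,\big\||n|^p\psi_\alpha\big\|<\infty.
$$
Expanding $e^{-itH}1_{\mathcal E_*}(H)\phi$ in this basis gives the required bound, uniformly in $t$, for every finitely supported $\phi$.

Finally, combine the at most $C$ unit energy intervals from Section 4. The excluded frequencies have measure at most $C/\ell\le\lambda^{-c}$. This proves Theorem 2. ∎

## 8. Proof of Theorem 1, and examples

Take $d=N\nu$, $m=N$ and $b=\nu$. Let $M_jn$ be the vector of $j$-th coordinates of $n_1,\dots,n_N$. Put $w(\theta)=\sum_iv(\theta_i)$ and $u=U/\lambda$. Then $\mathbf H=\lambda H_u$, and $\Xi$ contains every direction of $\mathbb R^N$.

If $v$ is $N$-nondegenerate, then $F=\emptyset$, and Theorem 2 gives part 1.

In general, suppose that $\sum_iv(\theta_i+s\xi_i)\equiv e$ with $\xi\ne0$. Since $v$ is nonconstant, at least two of the $\xi_i$ are nonzero. Averaging over $s$ gives
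$$e=\sum_{i:\ \xi_i=0}v(\theta_i).$$
Thus $F\subset\{0\}$ when $N=2$, and $F\subset[-(N-2),N-2]$ for the cosine. This gives parts 2 and 3. ∎

**Nondegenerate potentials.** Let $v_0$ be a real trigonometric polynomial, and let $\eta\ne0$ be real. Put $g(x)=1/(A-\cos2\pi x)$ with $A>1$. We show that $v=v_0+\eta g$ is $N$-nondegenerate for all $N$. Subtracting the mean does not affect this property.

Since $g$ is even, we may assume that all $\xi_i\ge0$ in the sum $\sum_ig(\theta_i+s\xi_i)$. The poles of $g$ in the upper half-plane are simple and are integer translates of one point, so they have a common residue. The residues of the summands in the upper half-plane are positive multiples of that residue, and cannot cancel. As $v_0$ is entire, $\sum_iv(\theta_i+s\xi_i)$ has a pole. It is therefore nonconstant.

For each $N$, nondegeneracy is an open condition in the uniform norm, by compactness of $\mathbb T^N\times\{|\xi|=1\}$. Consider the Banach space of real periodic functions that are holomorphic in a given strip and continuous on its closure. For large $A$, the examples above are dense in this space. Hence the functions that are $N$-nondegenerate for every $N$ form a dense $G_\delta$ set.

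**Interactions.** Suppose that $U$ has at most $L^{C_0}$ patterns on cubes of side $L\ge2$, as in [BK]. Then every real multiple of $U$ has pattern exponent $3C_0$. This includes periodic potentials and finite-range pair interactions of any strength.

Now let $U=\sum_{i<j}f(n_i-n_j)$ with $|f(x)|\le C_0\lambda e^{-|x|/C_0}$. For a translation vector $x$ and each pair $i<j$, record either the value of $x_i-x_j$ or the fact that $|x_i-x_j|>C_1L$. If $C_1$ is large, two translates of $U/\lambda$ with the same record differ by at most $e^{-L}$ on $Q_L$. The number of records is polynomial in $L$. So $U/\lambda$ has a pattern exponent depending only on $C_0$, $N$ and $\nu$.
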